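\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[The cubic moment for a given supercuspidal component]
{An Asymptotic Formula for the Cubic Moment of Modular $L$-values with a Given Supercuspidal Component of Depth Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

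\begin{document}

\begin{abstract}
We prove an asymptotic formula, as $p\to\infty$, for the cubic moment of central $L$-values over the holomorphic newforms of fixed weight $k\geq 12$ and level $p^2$ with a given supercuspidal component at $p$. This is a moment of Weyl strength, and no further average is taken. The proof covers the other local types of conductor $p^2$ as well. It combines a relative trace formula with a bound for bilinear forms in Soto-Andrade sums, which improves on orthogonality for lengths up to $p\exp(-(\log p)^{1/2+\epsilon})$.
\end{abstract}
\maketitle

\section{Introduction}

The cubic moment of central values was used by Conrey and Iwaniec \cite{CI} to prove the Weyl bound for quadratic twists. Their family has about $p$ members, each of conductor $p^2$. The method has since been applied to Dirichlet $L$-functions \cite{PY} and to forms with a given supercuspidal component \cite{HPY}.

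For families of this size, the off-diagonal part of the moment is a fourth moment of Dirichlet $L$-functions weighted by a character sum. Taking absolute values is enough for an upper bound, but it gives an estimate larger than the expected main term. An asymptotic formula requires cancellation in the off-diagonal part, and we prove such cancellation here.

Let $p$ be an odd prime and let $k\geq 12$ be even. Let $\rho$ be an irreducible representation of $PGL_2(\F_p)$ which is neither one-dimensional nor the Steinberg representation. Denote by $\cF_k(\rho)$ the set of normalized newforms $g$ of weight $k$, level $p^2$ and trivial character whose local component at $p$ contains $\rho$ on restriction to $PGL_2(\Z_p)$. These sets partition the newforms of level $p^2$. If $\rho$ is cuspidal, then the condition says that the local component is the supercuspidal representation compactly induced from $\rho$. All members of $\cF_k(\rho)$ have the same root number $i^k\epsilon_\rho$. We use the harmonic weights
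\[
\omega_g=\frac{p(p+1)}{\dim\rho}\,\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle g,g\rangle},
\qquad
\langle g,g\rangle=\int_{\Gamma_0(p^2)\backslash\mathbb H}|g(z)|^2y^k\frac{dx\,dy}{y^2}.
\]

\begin{thm}\label{thm-cubic}
Assume that $i^k\epsilon_\rho=1$. As $p\to\infty$ we have, uniformly in $\rho$,
\[
\sum_{g\in\cF_k(\rho)}\omega_g\,L(1/2,g)^3
=\frac83(\log p)^3+O_k\left((\log p)^{5/2}(\log\log p)^{7/2}\right).
\]
\end{thm}

For families with a given supercuspidal component, Hu, Petrow and Young \cite{HPY} proved upper bounds of Lindel\"of strength, that is, $O(p^\epsilon)$ in our normalization. When $\rho$ is not cuspidal, $\cF_k(\rho)$ consists of twists of forms of level dividing $p$, and it is the family of \cite{CI} or of \cite{PY}. The possibility of an asymptotic formula for prime moduli was raised in \cite{CI}. For quadratic twists, Petrow \cite{Pe} identified the main term predicted in \cite{CFKRS} and bounded the remainder by $O((\log p)^4)$. Recently Mujdei \cite{Mu} obtained an asymptotic formula for the families of \cite{PY} after a small additional average over the twisting character.

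\begin{remark}
The conjectures of \cite{CFKRS} predict a polynomial of degree three in $\log p$ and a power-saving error term. We obtain only the leading term, and we do not improve the Weyl exponent.
\end{remark}

The cancellation comes from an estimate for bilinear forms. Let $u$ be a unit vector in $\rho$ fixed by the diagonal torus, and put $\Phi(\gamma)=\langle\rho(\gamma)u,u\rangle$. For $s\in\F_p$ define
\begin{equation}\label{def-K}
K(s)=\frac{p-1}{\sqrt p}\,\Phi\begin{pmatrix}1&s\\1&1\end{pmatrix}\quad(s\neq0,1),
\qquad K(0)=K(1)=0.
\end{equation}

\begin{thm}\label{thm-bilinear}
There are absolute constants $c,C>0$ with the following property. If $2\leq X\leq p$, and if $(\alpha_m)$ and $(\beta_h)$ are supported on the non-zero integers of absolute value at most $p/X$, then
\[
\Big|\sum_{m,h}\alpha_m\beta_hK(h\overline m)\Big|
\leq C\sqrt p\,(\log p)^C\exp\left(-c\frac{(\log X)^2}{\log p}\right)\|\alpha\|_2\|\beta\|_2 .
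\]
\end{thm}

Orthogonality of characters and Deligne's theorem give the bound $2\sqrt p\,\|\alpha\|_2\|\beta\|_2$. Improvements of such bounds for lengths around $p^{1/2}$ can be found in \cite{KMS,FKMS}. Our application needs lengths $p^{1-o(1)}$, with explicit control of the $o(1)$.

We compare an upper bound for a high trace with a lower bound for the number of large singular values, as in Sarnak--Xue \cite{SX} and Bourgain--Gamburd \cite{BG}. Here the multiplicity comes from dilation by small primes, much as in Burgess's method \cite{Bu}. To bound the traces we show that they are lisse on configuration spaces. A theorem of Xu \cite{Xu} then converts a mean square estimate into a bound at every point.

In Section \ref{sec-2} we describe the function $\Phi$ and choose the test function. Section \ref{sec-3} contains an exact formula for the twisted second moment. Theorem \ref{thm-bilinear} is proved in Section \ref{sec-4} and Theorem \ref{thm-cubic} in Section \ref{sec-5}. The sheaf attached to $K$ is constructed in Appendix \ref{app}.

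\section{Notation and Preliminaries}\label{sec-2}

We write $\cL=\log p$, $e(x)=e^{2\pi ix}$, $d^\times y=dy/y$ and $\tau_\nu(m)=\sum_{ad=m}(a/d)^\nu$, with $\tau=\tau_0$. The quadratic character of a finite field is denoted by $\chi_2$. Implied constants are absolute in Section \ref{sec-4} and may depend on $k$ elsewhere.

\subsection{The spherical function}
Let $D$ be the diagonal torus of $PGL_2(\F_p)$ and let $w_0=\sm{0&-1\\1&0}$. The representation $\rho$ is attached to a cyclic group $T$ and a character $\theta\neq1$ of $T$ in one of two ways.
\begin{itemize}
\item $T$ is the group of elements of norm one in $\F_{p^2}^\times$, $\theta^2\neq1$, and $\rho$ is cuspidal. We put $\eta=-1$.
\item $T=\F_p^\times$, and $\rho$ is the principal series induced from $(\theta,\theta^{-1})$, or its constituent of dimension $p$ if $\theta^2=1$. We put $\eta=1$.
\end{itemize}
The restriction of $\rho$ to the Borel subgroup is the sum of the irreducible representation of dimension $p-1$ and at most two non-trivial characters. Hence no non-zero vector is fixed by the Borel subgroup, and the $D$-fixed vectors form the line $\mathbb Cu$. Define $\epsilon_\rho=\pm1$ by $\rho(w_0)u=\epsilon_\rho u$. The function $\Phi$ is bi-invariant under $D$, and
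\begin{equation}\label{weyl-sym}
\Phi(w_0\gamma)=\Phi(\gamma w_0)=\epsilon_\rho\Phi(\gamma).
\end{equation}
Let $\theta_2$ be the character of order two of $T$.

\begin{lemma}\label{lem-Phi}
Let $\gamma=\sm{a&b\\c&d}\in GL_2(\F_p)$. If $b=c=0$, then $\Phi(\gamma)=1$. If exactly one of $b,c$ vanishes, then $\Phi(\gamma)=-1/(p-1)$. If $abcd\neq0$ and $s=bc/(ad)$, then
\begin{equation}\label{soto}
\Phi(\gamma)=\frac{\eta}{p-1}\sum_{w\in T}(\theta\theta_2)(w)\,\chi_2\left(w+w^{-1}-2\,\frac{1+s}{1-s}\right).
\end{equation}
In particular $\Phi$ is real.
\end{lemma}

\begin{proof}
The function $\Phi\sm{1&x\\0&1}$ is constant on $x\neq0$. Its sum over $x\in\F_p$ vanishes, since the Borel subgroup fixes no non-zero vector. Together with \eqref{weyl-sym}, this settles the case $bc=0$.

Let $abcd\neq0$. Then $(p-1)\Phi(\gamma)=\sum_{t\neq0}\Theta\sm{ta&tb\\c&d}$, where $\Theta$ is the character of $\rho$. When $\eta=1$ we may take for $\Theta$ the character of the full principal series, because its one-dimensional constituent, if there is one, is non-trivial on $D$.

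Put $\sigma_w=w+w^{-1}+2$. By the character table, a non-scalar matrix $g$ satisfies
\[
\Theta(g)=
\begin{cases}
\eta\sum_{w\in T,\ \sigma_w=(\operatorname{tr}g)^2/\det g}\theta(w),&\operatorname{tr}g\neq0,\\
\theta(-1)\big(\eta+\chi_2(-\det g)\big),&\operatorname{tr}g=0.
\end{cases}
\]
Let $y=4ad/\det\gamma=4/(1-s)$. For $\sigma\neq0$, the equation $(ta+d)^2=\sigma t\det\gamma$ has $1+\chi_2(\sigma(\sigma-y))$ solutions $t$, all of them non-zero. The trace vanishes only for $t=-d/a$. As $\sum_w\theta(w)=0$, we get
\[
(p-1)\Phi(\gamma)=\eta\sum_{w\neq-1}\theta(w)\chi_2(\sigma_w)\chi_2(\sigma_w-y)+\theta(-1)\chi_2(y).
\]
Finally, $\chi_2(\sigma_w)=\theta_2(w)$ for $w\neq-1$, and $\theta_2(-1)=\eta\chi_2(-1)$. This gives \eqref{soto}.
\end{proof}

The sum in \eqref{soto} is a Soto-Andrade sum (see \cite{Ka93}). Fix a prime $l\neq p$ and an isomorphism $\overline\Q_l\simeq\mathbb C$, and put $S=\mathbb P^1-\{0,1,\infty\}$. The following proposition is proved in Appendix \ref{app}.

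\begin{prop}\label{prop-sheaf}
There is a lisse $\overline\Q_l$-sheaf $\cK$ of rank two on $S/\F_p$, pure of weight zero, whose trace function on $S(\F_p)$ is $K$ and whose traces over all finite extensions are real. It is tame and geometrically irreducible. Its local monodromy is not semisimple at $\infty$ and is not scalar at $1$.
\end{prop}

\subsection{The test function}
Suppose that an irreducible infinite-dimensional representation $\pi_p$ of $PGL_2(\Q_p)$ contains $\rho$. The vector $u$ is fixed by the inverse image of $D$ in $PGL_2(\Z_p)$, which is conjugate to the Hecke congruence subgroup of level $p^2$. In a representation of conductor at most $p$, the only representations of $PGL_2(\F_p)$ that occur are the trivial one and the Steinberg representation. So $\pi_p$ has conductor $p^2$. By uniqueness of the new vector, $\rho$ occurs once and $u$ is a translate of the new vector.

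For $g\in\cF_k(\rho)$, the classical form corresponding to $u$ is $g(z/p)$. It is modular for $\Gamma_0(p)\cap\Gamma^0(p)$, which has index $p(p+1)$ in $SL_2(\Z)$. Let $\lambda_g(n)$ be the normalized Hecke eigenvalues, so that $\lambda_g(n)=0$ for $p\mid n$. Put
\[
G(\alpha)=\Big(\frac p{2\pi}\Big)^\alpha\frac{\Gamma(k/2+\alpha)}{\Gamma(k/2)},
\qquad
\Lambda_g(\alpha)=G(\alpha)L(1/2+\alpha,g).
\]
Then
\begin{equation}\label{mellin}
\int_0^\infty g(iy/p)y^{k/2+\alpha}d^\times y=\Big(\frac p{2\pi}\Big)^{k/2}\Gamma(k/2)\Lambda_g(\alpha),
\end{equation}
and the action of $w_0$ gives $\Lambda_g(-\alpha)=i^k\epsilon_\rho\Lambda_g(\alpha)$. We assume $i^k\epsilon_\rho=1$ in Sections \ref{sec-3} and \ref{sec-5}.

We isolate the family by a matrix coefficient at $p$. This device is used for simple supercuspidal representations in \cite{KL12,PWZ}. Let $p\nmid n$, and define $f=\prod_vf_v$ on the adelic points of $PGL_2$ as follows.
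\begin{itemize}
\item $f_\infty$ is the conjugate of the lowest weight matrix coefficient of the discrete series of weight $k$, multiplied by the formal degree. Thus
\[
f_\infty\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{k-1}{4\pi}\frac{(2i)^k(ad-bc)^{k/2}}{(c-b+i(a+d))^k}
\]
for $ad-bc>0$, and $f_\infty=0$ otherwise.
\item $f_p$ equals $(\dim\rho)\Phi$ on $PGL_2(\Z_p)$ and vanishes elsewhere.
\item At the other places, $f_v$ is the characteristic function that defines the $n$-th Hecke operator.
\end{itemize}

By Schur orthogonality, $f_p$ projects onto the line $\mathbb Cu$. So convolution by $f$ acts as $\sqrt n\lambda_g(n)$ on the lift of $g(z/p)$ for each $g\in\cF_k(\rho)$, and it annihilates the orthogonal complement of these lifts. The squared norm of such a lift is $p^k\langle g,g\rangle/(p(p+1))$. We equate the spectral and geometric expansions of the kernel (see \cite{KL06}) at the points $z$ and $-\overline{z'}$ of $\mathbb H$, and obtain
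\begin{equation}\label{kernel}
\sum_{g\in\cF_k(\rho)}\omega_g\lambda_g(n)g\Big(\frac zp\Big)g\Big(\frac{z'}p\Big)
=\frac{\Gamma(k)}2\Big(\frac{ip}{2\pi}\Big)^kn^{\frac{k-1}2}
\sum_{\gamma}\frac{\Phi(\gamma)}{(czz'+dz+az'+b)^k}.
\end{equation}
Here $\gamma=\sm{a&b\\c&d}$ runs over all integral matrices of determinant $n$.

\section{The twisted second moment for a given type}\label{sec-3}

For $p\nmid n$, let
\[
\mathcal M(n;\alpha,\beta)=\sum_{g\in\cF_k(\rho)}\omega_g\lambda_g(n)\Lambda_g(\alpha)\Lambda_g(\beta).
\]
We evaluate this sum by the relative trace formula for the diagonal torus, as in \cite{RR}. The result has the same shape as the formula for level one in \cite{BF}. Define
\begin{gather*}
Z(s)=\frac{1-p^{-1-s}}{1-p^{-1}}\zeta(1+s),\qquad
P(\alpha,\beta)=G(\alpha)G(\beta)\sum_{ad=n}d^{-\alpha}a^{-\beta},\\
\mathcal D(n;\alpha,\beta)=\frac1{\sqrt n}\sum_{\delta,\delta'\in\{\pm1\}}P(\delta\alpha,\delta'\beta)Z(\delta\alpha+\delta'\beta).
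\end{gather*}
Since $P(\alpha,-\alpha)=P(-\alpha,\alpha)$, the singularities of $\mathcal D$ at $\alpha=\pm\beta$ are removable.

\begin{prop}\label{prop-second}
For $\alpha,\beta\in i\mathbb R$ we have $\mathcal M(n;\alpha,\beta)=\mathcal D(n;\alpha,\beta)+\mathcal R(n;\alpha,\beta)$, where
\[
\mathcal R(n;\alpha,\beta)=n^{\frac{k-1}2}\sum_{\substack{m-h=n\\ mh\neq0}}C(m,h)J(m,h),
\]
and the factors $C$ and $J$ have the following properties.
\begin{enumerate}
\item If $p\nmid mh$, then
\[
C(m,h)=\frac{\sqrt p}{p-1}K(h\overline m)\,\tau_{\frac{\alpha-\beta}2}(|m|)\,\tau_{\frac{\alpha+\beta}2}(|h|).
\]
If $p\mid mh$, then $C(m,h)\ll\tau(|m|)\tau(|h|)(p^{-1}+\mathbf 1_{p^2\mid mh})$.
\item $J$ is a smooth function of the real variables $m\geq h$, $mh\neq0$. Let $H$ and $H'$ be the larger and the smaller of $|m|$ and $|h|$. Then, uniformly in $\alpha$ and $\beta$,
\begin{equation}\label{J-bound}
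(m\partial_m)^{j_1}(h\partial_h)^{j_2}J(m,h)\ll_{j_1,j_2}H^{-k/2}\log(2H/H').
\end{equation}
\end{enumerate}
\end{prop}

\subsection{The spectral side}
Put $z=iy$ and $z'=iy'$ in \eqref{kernel}, multiply by $y^{k/2+\alpha}y'^{k/2+\beta}$ and integrate. With $r=\sqrt{yy'}$ and $v=\sqrt{y/y'}$, formula \eqref{mellin} gives
\begin{equation}\label{rtf}
\mathcal M(n;\alpha,\beta)=\frac{i^k\Gamma(k)}{\Gamma(k/2)^2}n^{\frac{k-1}2}
\int_0^\infty\!\!\int_0^\infty\sum_\gamma
\frac{\Phi(\gamma)\,r^{\alpha+\beta}v^{\alpha-\beta}}{\big(b/r-cr+i(dv+a/v)\big)^k}\,d^\times r\,d^\times v.
\end{equation}
We split the sum into the disjoint parts $bc=0$, $ad=0$ and $abcd\neq0$. We shall see that each part is absolutely integrable. By continuity we may assume $\alpha\neq\pm\beta$.

\subsection{The singular orbits}
Consider the terms with $bc=0$. At the cost of a factor $2$ we may take $a,d>0$. Put $\Phi_b=\Phi\sm{1&b\\0&1}=(p-1)^{-1}\sum_{j\in\F_p^\times}e(jb/p)$. By the Lipschitz formula,
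\begin{equation}\label{lipschitz}
F(x):=\sum_{b\in\Z}\frac{\Phi_b}{(b/x+i)^k}
=\frac{i^{-k}(2\pi x)^k}{(p-1)\Gamma(k)}\sum_{j\geq1,\ p\nmid j}\Big(\frac jp\Big)^{k-1}e^{-2\pi jx/p}.
\end{equation}
Thus $F(x)=i^{-k}+O(x^k)$ as $x\to0$, and $F$ decays exponentially as $x\to\infty$.

Fix $a$ and $d$, and put $A=dv+a/v\geq2$. The terms with $bc=0$ add up to
\[
A^{-k}\left(F(rA)+F(A/r)-i^{-k}\right).
\]
This function is absolutely integrable in $r$ and $v$. Write $i^{-k}=i^{-k}\mathbf 1_{r<1}+i^{-k}\mathbf 1_{r\geq1}$. We find that its Mellin transform in $r$ at $s=\alpha+\beta$ equals
\[
A^{-k-s}\widetilde F(s)+A^{-k+s}\widetilde F(-s),
\]
where $\widetilde F$ is the Mellin transform of $F$, continued from $\Re s>0$. By \eqref{lipschitz} and the beta integral,
\begin{gather*}
\widetilde F(s)=i^{-k}\frac{\Gamma(k+s)}{\Gamma(k)}\Big(\frac p{2\pi}\Big)^sZ(s),\\
\int_0^\infty A^{-k-s}v^{\alpha-\beta}d^\times v
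=\frac{\Gamma(k/2+\alpha)\Gamma(k/2+\beta)}{2\Gamma(k+s)}d^{-k/2-\alpha}a^{-k/2-\beta}.
\end{gather*}
So the first term contributes $n^{-1/2}P(\alpha,\beta)Z(\alpha+\beta)$ to \eqref{rtf}. The second is obtained by replacing $(\alpha,\beta)$ with $(-\beta,-\alpha)$. Since $P$ is symmetric, it contributes $n^{-1/2}P(-\alpha,-\beta)Z(-\alpha-\beta)$.

By \eqref{weyl-sym} and $i^k\epsilon_\rho=1$, the substitution $\gamma\mapsto w_0\gamma$, $y\mapsto1/y$ carries the terms with $ad=0$ to those with $bc=0$, and it replaces $\alpha$ by $-\alpha$. This gives the other two terms of $\mathcal D$.

\subsection{The regular orbits}
Let $m=ad\neq0$ and $h=bc\neq0$. We rescale $r$ by $|b/c|^{1/2}$ and $v$ by $|a/d|^{1/2}$. The value $\Phi(\gamma)$ is unchanged if $(a,d)$ or $(b,c)$ is multiplied by $-1$. So these terms give $\mathcal R$, with
\begin{gather*}
C(m,h)=\sum_{\substack{ad=m,\ bc=h\\a,b>0}}\Phi(\gamma)\Big|\frac ad\Big|^{\frac{\alpha-\beta}2}\Big|\frac bc\Big|^{\frac{\alpha+\beta}2},\\
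J(m,h)=\frac{2i^k\Gamma(k)}{\Gamma(k/2)^2}\sum_\pm\int_0^\infty\!\!\int_0^\infty Q_\pm^{-k}\,r^{\alpha+\beta}v^{\alpha-\beta}d^\times r\,d^\times v,\\
Q_\pm=\pm|h|^{1/2}\big(r^{-1}-\sgn(h)r\big)+i|m|^{1/2}\big(v^{-1}+\sgn(m)v\big).
\end{gather*}
Assertion (1) follows from Lemma \ref{lem-Phi} and \eqref{weyl-sym}.

For (2), note that
\[
|Q_\pm|^2=|h|(r^2+r^{-2})+|m|(v^2+v^{-2})+2(m-h).
\]
For $m\geq h$, the integral of $|Q_\pm|^{-k}$ is therefore $O(H^{-k/2}\log(2H/H'))$. Each derivative $(m\partial_m)^{j_1}(h\partial_h)^{j_2}Q_\pm$ is at most $|Q_\pm|$ in absolute value, so \eqref{J-bound} follows. The same bound justifies the interchange of sum and integral. This proves Proposition \ref{prop-second}.

\section{Bilinear forms with Soto-Andrade sums}\label{sec-4}

Let $E/\F_p$ be a finite extension with $q$ elements. Let $K_E$ be the trace function of $\cK$, extended by zero to $s=0,1$. By Proposition \ref{prop-sheaf}, the Euler characteristic formula and Deligne's theorem \cite{De},
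\begin{equation}\label{mellin-bound}
\Big|\sum_sK_E(s)\chi(s)\Big|\leq2\sqrt q
\end{equation}
for every character $\chi$ of $E^\times$. For $t\in E$, define an operator on $\ell^2(E)$ by
\[
(A_tf)(x)=\frac1{\sqrt q}\sum_{s\in E}K_E(s)f\big(t+s(x-t)\big).
\]
Put $\psi(x)=e(\Tr_{E/\F_p}(x)/p)$ and $e_m(x)=q^{-1/2}\psi(mx)$. In this orthonormal basis,
\begin{equation}\label{matrix}
\langle A_te_m,e_h\rangle=\psi(t(m-h))U(h,m),
\end{equation}
where $U(h,m)=q^{-1/2}K_E(h/m)$ for $mh\neq0$, $U(0,0)=\kappa_E:=q^{-1/2}\sum_sK_E(s)$, and $U(h,m)=0$ otherwise. By \eqref{mellin-bound} we have $\|A_t\|\leq2$.

For $\mathbf t=(t_1,\dots,t_{2r})\in E^{2r}$, let
\[
\cT_E(\mathbf t)=\Tr\left(A_{t_1}^*A_{t_2}\cdots A_{t_{2r-1}}^*A_{t_{2r}}\right).
\]

\begin{prop}\label{prop-trace}
There is an absolute constant $C_1$ such that
\[
|\cT_{\F_p}(\mathbf t)|\leq(C_1r)^{C_1r}
\]
whenever at least four values occur exactly once in $\mathbf t\in\F_p^{2r}$.
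\end{prop}

\subsection{The mean square}
Let $\|\cdot\|_{S^4}$ be the Schatten norm of exponent four, and put $\Psi=q^{-1}\sum_{t\in E}A_t\otimes\overline{A_t}$.

\begin{lemma}\label{lem-S4}
We have $\|\Psi\|_{S^4}\ll1$.
\end{lemma}

\begin{proof}
By \eqref{matrix}, $\Psi$ is the orthogonal direct sum over $b\in E$ of the matrices
\[
\Psi_b(h,m)=U(h,m)U(h+b,m+b).
\]
The Hilbert--Schmidt norm of $\Psi_0$ is bounded, and scaling identifies each $\Psi_b$ with $b\neq0$ with $\Psi_1$. It remains to show that $\|\Psi_1\|_{S^4}^4\ll q^{-1}$.

Since $K_E(1)=0$, the entry $\Psi_1(h,m)$ vanishes unless $h,m\notin\{0,-1\}$ and $m\neq h$. In that case it is $q^{-1}$ times the trace at $m$ of the sheaf
\[
\cG_h=\cK_1\otimes\cK_2,\qquad
\cK_1=\Big[m\mapsto\frac hm\Big]^*\cK,\qquad
\cK_2=\Big[m\mapsto\frac{h+1}{m+1}\Big]^*\cK.
\]

The geometric monodromy group of $\cK$ is irreducible and contains a non-trivial unipotent element, so it contains $SL_2$. At $m=0$, the sheaf $\cK_2$ is lisse while $\cK_1$ has non-semisimple monodromy. Hence the geometric monodromy group of $\cK_1\oplus\cK_2$ contains an element $(g,1)$ with $g\neq1$ unipotent. Taking conjugates, we see that it contains $SL_2\times1$. The same argument at $m=-1$ shows that it contains $1\times SL_2$. Thus $\cG_h$ is geometrically irreducible.

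The sheaf $\cG_h$ is ramified at $m=h$, because $\cK$ has non-scalar monodromy at $1$. For $h'\neq h$, the sheaf $\cG_{h'}$ is lisse there. So $\cG_h$ and $\cG_{h'}$ are not geometrically isomorphic. Both are tame and pure of weight zero, with rank four and four singular points. Deligne's theorem gives
\[
\sum_m\Psi_1(h,m)\overline{\Psi_1(h',m)}\ll q^{-3/2}\qquad(h\neq h').
\]
For $h=h'$ this sum is $O(q^{-1})$. Squaring and summing over $h$ and $h'$, we obtain $\|\Psi_1\|_{S^4}^4\ll q^{-1}$.
\end{proof}

Fix a partition of $\{1,\dots,2r\}$ into $\nu$ blocks, at least four of which are singletons. Let $\Conf_\nu\subset\mathbb A^\nu$ be the variety of $\nu$-tuples of distinct points. We identify its points with the tuples $\mathbf t$ whose coincidences are described by the partition.

We have
\[
|\cT_E(\mathbf t)|^2=\Tr\left((A_{t_1}\otimes\overline{A_{t_1}})^*(A_{t_2}\otimes\overline{A_{t_2}})\cdots(A_{t_{2r}}\otimes\overline{A_{t_{2r}}})\right).
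\]
By positivity, we may extend the sum of this quantity over $\Conf_\nu(E)$ to all of $E^\nu$. Averaging over four singleton variables replaces four factors by $\Psi$ or $\Psi^*$. The other factors have operator norm at most $4$. By H\"older's inequality for Schatten norms and Lemma \ref{lem-S4},
\begin{equation}\label{mean-square}
\sum_{\mathbf t\in\Conf_\nu(E)}|\cT_E(\mathbf t)|^2\ll16^rq^\nu
\qquad\text{for every }E.
\end{equation}

\subsection{The proof of Proposition \ref{prop-trace}}
We use the following three results.

\begin{enumerate}
\item[(a)] \cite[Section 4.7]{Ka80}. Let $\pi:V\to W$ be the complement of a relative normal crossings divisor in a smooth projective $W$-scheme. If $\cG$ is lisse on $V$ and tame along this divisor, then all the sheaves $R^i\pi_!\cG$ are lisse.

\item[(b)] \cite[Theorem 12]{Ka01}. Let $f_1,\dots,f_j$ be polynomials in $N$ variables. Consider a tensor product of Kummer sheaves attached to the $f_i$, on the open subset $f_1\cdots f_j\neq0$ of $\mathbb A^N$. The sum of its compactly supported Betti numbers is at most $(C(1+j+\sum\deg f_i))^N$, with $C$ absolute.

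\item[(c)] \cite[Theorem 3.5]{Xu}. Let $W/\F_p$ be smooth and geometrically connected. Let $\phi_E$ be the trace functions of a formal difference of lisse sheaves on $W$, mixed of integer weights and of total rank $B$. If $\sum_{x\in W(E)}|\phi_E(x)|^2=O(q^{\dim W})$ as $E$ varies, then $|\phi_E(x)|\leq B$ for all $E$ and $x$.
\end{enumerate}

In the basis of point masses, $A_t$ is the real matrix
\[
A_t(x,y)=
\begin{cases}
q^{-1/2}K_E\left(\dfrac{y-t}{x-t}\right),&x,y,t\text{ distinct},\\
\kappa_E,&x=y=t,\\
0,&\text{otherwise}.
\end{cases}
\]
Expand $\cT_E(\mathbf t)$ as a sum over $(x_1,\dots,x_{2r})\in E^{2r}$ of products of $2r$ such entries. Split this sum according to which of the $x_i$ are equal to each other and to the $t_i$. There are at most $(4r)^{2r}$ patterns. A pattern in which the $x_i$ take $j\leq2r$ new values gives a sum over the fibre at $\mathbf t$ of the projection
\[
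\pi:\Conf_{\nu+j}\to\Conf_\nu.
\]

For a given pattern, each matrix entry falls in a fixed one of the three cases above. In the first case it is the trace function of a pull-back of $\cK(1/2)$ by a cross-ratio of three coordinates and $\infty$. In the second case it is minus the trace of Frobenius on $H^1_c(S_{\overline\F_p},\cK)(1/2)$. So the product either vanishes identically or is, up to sign, the trace function of a lisse sheaf $\cG$ on $\Conf_{\nu+j}$, mixed of integer weights.

Add $\infty$ as a marked point. Then $\pi$ is a base change of the forgetful map $M_{0,\nu+j+1}\to M_{0,\nu+1}$. Over $M_{0,\nu+1}$, the space $\overline M_{0,\nu+j+1}$ is smooth and projective, and its boundary is a relative normal crossings divisor \cite{Kn}. Every cross-ratio extends to a morphism to $\overline M_{0,4}=\mathbb P^1$. Since $\cK$ is tame, $\cG$ is tame along the boundary. By (a), the sheaves $R^i\pi_!\cG$ are lisse on $\Conf_\nu$. By \cite{De} they are mixed of integer weights.

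To bound their ranks, insert the definition \eqref{def-sheaf} of $\cK$ in each factor. By the K\"unneth formula and the Leray spectral sequence, the geometric stalks of $R\pi_!\cG$ are, up to a shift, the cohomology of a product of Kummer sheaves. This product involves at most $6r$ variables and $O(r^2)$ polynomials of bounded degree. By (b), the total rank of the $R^i\pi_!\cG$ is at most $(C'r^2)^{6r}$ with $C'$ absolute.

Summing over the patterns, we see that $\cT_E$ is the trace function on $\Conf_\nu$ of a formal difference of lisse sheaves of total rank at most $(C_1r)^{C_1r}$. Proposition \ref{prop-trace} now follows from \eqref{mean-square} and (c).

\subsection{The proof of Theorem \ref{thm-bilinear}}
Take $E=\F_p$. Since $\|A_0\|\leq2$, we may assume that $X$ is large. Put
\[
R=\lfloor X^{1/3}\rfloor,\qquad r=1+\Big\lceil\frac{\cL}{\log R}\Big\rceil,\qquad M=\frac1R\sum_{t=1}^RA_t.
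\]
Then $\Tr(M^*M)^r$ is the average of $\cT_{\F_p}(\mathbf t)$ over $\mathbf t\in\{1,\dots,R\}^{2r}$.

A tuple not covered by Proposition \ref{prop-trace} takes at most $r+1$ distinct values. There are at most $R^{r+1}(r+1)^{2r}$ such tuples, and for each of them $|\cT_{\F_p}(\mathbf t)|\leq4^rp$. Since $R^{r-1}\geq p$, we obtain
\begin{equation}\label{trace-bound}
\Tr(M^*M)^r\leq(C_2r)^{C_2r}
\end{equation}
with $C_2$ absolute.

Next we bound this trace from below. Normalize $\|\alpha\|_2=\|\beta\|_2=1$ and put
\[
B=p^{-1/2}\Big|\sum_{m,h}\alpha_m\beta_hK(h\overline m)\Big|.
\]
For each prime $\ell\leq R$, define the unit vectors
\[
a_\ell=\sum_m\alpha_me_{\ell m},\qquad b_\ell=\sum_h\overline{\beta_h}e_{\ell h}.
\]
By \eqref{matrix},
\[
\langle A_ta_\ell,b_\ell\rangle=p^{-1/2}\sum_{m,h}\alpha_m\beta_hK(h\overline m)\,e\Big(\frac{t\ell m}p\Big)e\Big(-\frac{t\ell h}p\Big).
\]
For $1\leq t\leq R$, each exponential differs from $1$ by at most $2\pi R^2/X\leq2\pi/R$. Since $\|A_0\|\leq2$, removing both exponentials changes the sum by at most $8\pi/R$. Therefore
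\begin{equation}\label{large}
\|Ma_\ell\|\geq B':=\max(B-8\pi/R,0).
\end{equation}

The integers $\ell m$ that occur satisfy $0<|\ell m|<p/2$, and an integer in this range has at most $2\cL$ prime factors. By Cauchy's inequality, every $f\in\ell^2(\F_p)$ satisfies
\[
\sum_{\ell\leq R}|\langle f,a_\ell\rangle|^2
\leq\sum_{\ell\leq R}\ \sum_{\substack{0<|j|<p/2\\ \ell\mid j}}|\langle f,e_j\rangle|^2\leq2\cL\|f\|^2.
\]
We apply this to an orthonormal eigenbasis of $M^*M$. With Jensen's inequality and \eqref{large}, we get
\[
\pi(R)B'^{\,2r}\leq\sum_{\ell\leq R}\langle(M^*M)^ra_\ell,a_\ell\rangle\leq2\cL\Tr(M^*M)^r.
\]
Now use \eqref{trace-bound}, together with $\pi(R)\gg R^{1/2}$ and $r\ll\cL/\log X$. This gives
\[
B\ll R^{-1}+\cL^{O(1)}R^{-1/(4r)}\ll\cL^{O(1)}\exp\left(-c\frac{(\log X)^2}{\cL}\right),
\]
which is Theorem \ref{thm-bilinear}.

\section{The cubic moment}\label{sec-5}

Let $p$ be large, and put
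\[
X=\exp\big(C_3\sqrt{\cL\log\cL}\big),\qquad Y=X^2.
\]
We choose the absolute constant $C_3$ so that the bound in Theorem \ref{thm-bilinear} is at most $\cL^{-10}\sqrt p\,\|\alpha\|_2\|\beta\|_2$. As in Soundararajan--Young \cite{SY} and Li \cite{Li}, we separate from the approximate functional equation the terms whose length is close to the square root of the conductor.

\subsection{Decomposition of the central value}
For $x>0$, let
\[
I_g(x)=\frac1{2\pi i}\int_{(1)}\Lambda_g(s)x^se^{s^2}\frac{ds}s
=\sum_{p\nmid n}\frac{\lambda_g(n)}{\sqrt n}V\Big(\frac n{px}\Big),
\]
where
\[
V(y)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(k/2+s)}{\Gamma(k/2)}(2\pi y)^{-s}e^{s^2}\frac{ds}s.
\]
Shifting the contour gives $V(y)=1+O(y)$ and $y^jV^{(j)}(y)\ll_{j,A}(1+y)^{-A}$. The functional equation gives $I_g(x)+I_g(1/x)=L(1/2,g)$.

Put
\[
L=L(1/2,g)=2I_g(1),\qquad L^\flat=2I_g(1/Y),\qquad L^\sharp=L-L^\flat.
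\]
Then $L^\sharp=I_g(Y)-I_g(1/Y)$, and moving the contour to $\Re s=0$ gives
\begin{equation}\label{sharp}
L^\sharp=\int_{-\infty}^\infty\Lambda_g(iu)W(u)\,du,\qquad W(u)=e^{-u^2}\frac{\sin(u\log Y)}{\pi u}.
\end{equation}
We shall use the identity
\begin{equation}\label{split}
L^3=L^\flat L^2+L^\flat LL^\sharp+L(L^\sharp)^2.
\end{equation}

For $1\leq N\leq p$ and real $u,v$, define
\[
\mathbf D_N(u,v)=2\sum_{p\nmid n}\frac{V(n/N)}{\sqrt n}\mathcal D(n;iu,iv),\qquad
\mathbf R_N(u,v)=2\sum_{p\nmid n}\frac{V(n/N)}{\sqrt n}\mathcal R(n;iu,iv),
\]
and put $\mathbf M_N=\mathbf D_N+\mathbf R_N$. By \eqref{sharp}, \eqref{split} and Proposition \ref{prop-second},
\begin{multline}\label{three-terms}
\sum_{g\in\cF_k(\rho)}\omega_gL(1/2,g)^3=\mathbf M_{p/Y}(0,0)+\int\mathbf M_{p/Y}(0,v)W(v)\,dv\\
+\iint\mathbf M_p(u,v)W(u)W(v)\,du\,dv.
\end{multline}
The estimates below are stated in terms of
\[
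\mu(v)=\min(\cL,|v|^{-1})+\log(2+|v|).
\]

\subsection{The contribution of the singular orbits}

\begin{lemma}\label{lem-D}
For $1\leq N\leq p$ we have $\mathbf D_N(u,v)\ll\cL^2(\mu(u+v)+\mu(u-v))$. Moreover,
\[
\mathbf D_{p/Y}(0,0)=\frac83\cL^3+O(\cL^2\log Y).
\]
\end{lemma}

\begin{proof}
On the imaginary axis we have $|G|\leq1$ and $G'\ll\cL$. Put $\xi=u+v$ and consider the sum
\begin{equation}\label{pair}
P(iu,iv)Z(i\xi)+P(-iu,-iv)Z(-i\xi).
\end{equation}
If $|\xi|\geq1/\cL$, then $Z(\pm i\xi)\ll\mu(\xi)$, so \eqref{pair} is $O(\tau(n)\mu(\xi))$.

If $|\xi|<1/\cL$, then $Z(\pm i\xi)=\pm(i\xi)^{-1}+O(1)$. The difference $P(iu,iv)-P(-iu,-iv)$ vanishes at $v=-u$, and its derivative in $v$ is $O(\tau(n)\log(pn))$. So \eqref{pair} is $O(\tau(n)\log(pn))$.

The other two terms of $\mathcal D$ are obtained by replacing $v$ with $-v$. Thus
\[
\mathcal D(n;iu,iv)\ll\frac{\tau(n)}{\sqrt n}\Big(1+\frac{\log n}{\cL}\Big)\big(\mu(u+v)+\mu(u-v)\big),
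\]
and summing over $n$ gives the first assertion.

Since $P(\alpha,\alpha)=\tau(n)G(\alpha)^2n^{-\alpha}$, the value of \eqref{pair} at $u=v=0$ is $\tau(n)(\log(p^2/n)+O(1))$. Therefore
\begin{align*}
\mathbf D_{p/Y}(0,0)&=4\sum_{p\nmid n}\frac{\tau(n)}nV\Big(\frac{nY}p\Big)\Big(\log\frac{p^2}n+O(1)\Big)\\
&=4\int_0^{\cL-\log Y}x(2\cL-x)\,dx+O(\cL^2).
\end{align*}
This gives the second assertion.
\end{proof}

\subsection{The contribution of the regular orbits}

\begin{lemma}\label{lem-R}
We have
\begin{align*}
\mathbf R_p(u,v)&\ll\cL(\log X)\,\mu(u+v)\mu(u-v),\\
\mathbf R_{p/Y}(u,v)&\ll\cL^{-8}\mu(u+v)\mu(u-v).
\end{align*}
\end{lemma}

\begin{proof}
By Proposition \ref{prop-second},
\[
\mathbf R_N(u,v)=2\sum_{\substack{mh\neq0\\p\nmid m-h}}C(m,h)\Omega(m,h),
\]
where $\Omega(m,h)=(m-h)^{k/2-1}V((m-h)/N)J(m,h)$ for $m>h$, and $\Omega(m,h)=0$ for $m\leq h$. Since $k\geq12$, the function $\Omega$ is of class $C^2$ on $mh\neq0$.

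For $j_1+j_2\leq2$, applying $(m\partial_m)^{j_1}(h\partial_h)^{j_2}$ to the factor in front of $J$ gives $O(H^2\min(H,N)^{k/2-3})$. By \eqref{J-bound},
\begin{equation}\label{Omega}
(m\partial_m)^{j_1}(h\partial_h)^{j_2}\Omega(m,h)\ll\frac{\log(2H/H')}H\min\Big(1,\frac NH\Big)^3.
\end{equation}
The terms with $p\mid mh$ have $H\geq p$. By Proposition \ref{prop-second}(1) and \eqref{Omega}, they contribute
\[
\ll\sum_{H=2^j\geq p}\frac{H^2}{p^2}H^{-1+\epsilon}\Big(\frac pH\Big)^3\ll p^{-1+\epsilon}.
\]
In the remaining terms we may drop the condition $p\nmid m-h$, because $K(1)=0$.

Fix the signs of $m$ and $h$, and apply a smooth dyadic partition of unity to $|m|$ and $|h|$. We now write $H\geq H'$ for the two dyadic sizes. A $C^2$ function supported in a bounded box in $\mathbb R^2$ has an integrable Fourier transform, whose $L^1$ norm is bounded in terms of the $C^2$ norm. So Fourier inversion in $\log|m|$ and $\log|h|$ separates the variables, at the cost of the right side of \eqref{Omega}. We are left with sums
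\begin{equation}\label{piece}
p^{-1/2}\sum_{p\nmid mh}\alpha_m\beta_hK(h\overline m),\qquad
|\alpha_m|\leq\big|\tau_{\frac{i(u-v)}2}(|m|)\big|,\quad|\beta_h|\leq\big|\tau_{\frac{i(u+v)}2}(|h|)\big|,
\end{equation}
in which one variable is at most $2H$ and the other at most $2H'$ in absolute value.

At a prime $\ell$ we have $|\tau_{i\xi/2}(\ell)|^2=2+2\cos(\xi\log\ell)$. The upper bound for non-negative multiplicative functions in \cite[Theorem 01]{HT} gives, for $x\geq2$,
\[
\sum_{m\leq x}|\tau_{i\xi/2}(m)|^2\ll x(\log x)\Big|\zeta\Big(1+\frac1{\log x}+i\xi\Big)\Big|^2
\ll x\cL\,\mu(\xi)^2\Big(1+\frac xp\Big)^{1/2}.
\]
Hence
\[
\|\alpha\|_2\|\beta\|_2\ll(HH')^{1/2}(1+H/p)^{1/2}\cL\,\mu(u+v)\mu(u-v).
\]

If $2H\leq p/X$, then \eqref{piece} is at most $\cL^{-10}\|\alpha\|_2\|\beta\|_2$ by Theorem \ref{thm-bilinear}. For any $H$ it is $O((1+H/p)\|\alpha\|_2\|\beta\|_2)$, as we see by reducing $m$ and $h$ modulo $p$ and using $\|A_0\|\leq2$. The sum of $(H'/H)^{1/2}\log(2H/H')$ over dyadic $H'\leq H$ is bounded. Therefore
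\[
\frac{\mathbf R_N(u,v)}{\cL\,\mu(u+v)\mu(u-v)}
\ll\cL^{-9}+\sum_{H=2^j>p/(2X)}\min\Big(1,\frac NH\Big)^3\Big(1+\frac Hp\Big)^{3/2}.
\]
The last sum is $O(\log X)$ for $N=p$, and it is $O(X^{-3})$ for $N=p/X^2$.
\end{proof}

\subsection{The proof of Theorem \ref{thm-cubic}}
We have $W(u)\ll e^{-u^2}\min(\log Y,|u|^{-1})$ and $\int_{-1}^1\mu(v)\,dv\ll\log\cL$. It follows that $\int|W(u)|\,du\ll\log\cL$, and that
\begin{align*}
\int|W(v)|\,\mu(v)\,dv&\ll(\log Y)\log\cL,\\
\iint|W(u)W(v)|\,\mu(u\pm v)\,du\,dv&\ll(\log Y)(\log\cL)^2,\\
\iint|W(u)W(v)|\,\mu(u+v)\mu(u-v)\,du\,dv&\ll(\log Y)^2(\log\cL)^2.
\end{align*}
For the last bound we use $W(u)\ll e^{-u^2}\log Y$ and take $u+v$ and $u-v$ as variables.

We insert Lemmas \ref{lem-D} and \ref{lem-R} in \eqref{three-terms}. The two terms involving $\mathbf R_{p/Y}$ are $O(1)$, and we obtain
\[
\sum_{g\in\cF_k(\rho)}\omega_gL(1/2,g)^3=\frac83\cL^3+O\Big(\big(\cL^2\log X+\cL(\log X)^3\big)(\log\cL)^2\Big).
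\]
Since $\log X\asymp(\cL\log\cL)^{1/2}$, this is Theorem \ref{thm-cubic}.

\appendix
\section{The sheaf attached to the spherical function}\label{app}

We prove Proposition \ref{prop-sheaf}. Write $T=\mathbf T(\F_p)$, where $\mathbf T$ is a one-dimensional torus over $\F_p$. Let $\mathbf L_{\theta\theta_2}$ be the rank one sheaf on $\mathbf T$ attached to $\theta\theta_2$ by the Lang isogeny, and let $\mathbf L_{\chi_2}$ be the quadratic Kummer sheaf. Put
\[
\varphi(w,s)=w+w^{-1}-2\,\frac{1+s}{1-s}.
\]
Let $\operatorname{pr}$ be the projection to $S$ from the open subset $\varphi\neq0$ of $\mathbf T\times S$, and define
\begin{equation}\label{def-sheaf}
\cK=R^1\operatorname{pr}_!\big(\mathbf L_{\theta\theta_2}\otimes\varphi^*\mathbf L_{\chi_2}\big)\otimes(-\eta p^{-1/2})^{\deg}.
\end{equation}

The divisor $\varphi=0$ is finite \'etale of degree two over $S$. So each geometric fibre of $\operatorname{pr}$ is $\mathbb P^1$ minus four points. The rank one sheaf is tame, and it is ramified along $\varphi=0$. Hence $R^0\operatorname{pr}_!$ and $R^2\operatorname{pr}_!$ vanish, and $\cK$ is lisse of rank two. By the Lefschetz formula, \eqref{def-K} and \eqref{soto}, its trace function on $S(\F_p)$ is $K$. The substitution $w\mapsto w^{-1}$ shows that all its traces are real.

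The remaining properties can be checked over $\F_{p^2}$. There $\mathbf T$ splits, $\theta_2$ becomes $\chi_2$, and $\theta$ becomes a non-trivial multiplicative character $\theta'$. Let $E\supset\F_{p^2}$, and extend the characters to $E$ by the norm. The equation $(x+s)(x+1)=(1-s)wx$ in $x$ has discriminant $(1-s)^2w\varphi(w,s)$, and $x=0$ is not a solution. Since $\theta'\neq1$, it follows that
\begin{align*}
\sum_{w\in E^\times}\theta'(w)\chi_2(w\varphi(w,s))
&=\sum_{x\in E^\times}\theta'\Big(\frac{(x+s)(x+1)}{(1-s)x}\Big)\\
&=\overline{\theta'}(1-s)\sum_{xx'=s}\theta'(1+x)\theta'(1+x').
\end{align*}

Up to sign, the last convolution is the trace function of a geometrically constant twist of a hypergeometric sheaf of type $(2,2)$. Its local characters are $(1,1)$ at $0$ and a repeated non-trivial character at $\infty$. By \cite[Theorem 8.4.2]{Ka90}, this sheaf is lisse on $S$, tame, geometrically irreducible, and pure of weight one in this normalization. Its monodromy at $\infty$ is a single Jordan block of size two, and its monodromy at $1$ is a non-trivial pseudoreflection.

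By the Chebotarev theorem and irreducibility, $\cK$ is isomorphic over $\F_{p^2}$ to the tensor product of this sheaf with a tame sheaf of rank one and weight $-1$. All the assertions of Proposition \ref{prop-sheaf} follow.

\end{document}
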